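\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\spn}{\operatorname{span}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[ZK asymptotic stability in the optimal cone]{Asymptotic stability of Zakharov--Kuznetsov solitary waves: the optimal cone and the full subcritical range}
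\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Zakharov--Kuznetsov equation
$$\partial_t u+\partial_x\Delta u+\partial_x u^2=0$$
on $\R^3$. For data within distance $\alpha$ of the ground state in $H^1$, we show that the solution converges in $H^1$ to a solitary wave on the region $x>C\alpha^4t-\sqrt3\,|y|$, and that neither the slope $\sqrt3$ nor the power $\alpha^4$ can be improved. The proof uses no numerical computation. It also gives asymptotic stability in every dimension $d\ge2$ and for every $L^2$-subcritical power, in a class of weak solutions that exist for all $H^1$ data. The main new ingredient is the absence of nonzero embedded eigenvalues for the linearized operator.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
$$
\text{(3D ZK)}\qquad\qquad \partial_tu+\partial_x\Delta u+\partial_xu^2=0\qquad\text{on }\R^3,
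$$
which Zakharov \& Kuznetsov \cite{ZK} introduced for ion-acoustic waves in a magnetized plasma, together with its generalization
$$
\text{(gZK)}\qquad \partial_tu+\partial_x(\Delta u+f(u))=0,\qquad f(u)=|u|^{p-1}u\ \text{ or }\ f(u)=|u|^p .
$$
Here $u$ is real valued and $\bx=(x,y)\in\R\times\R^{d-1}$. Throughout, we work in the $L^2$-subcritical range
$$d\ge2,\qquad 1<p<1+\tfrac4d .$$
Put $F(u)=\int_0^uf$ and $e(u)=|\nabla u|^2-2F(u)$. The mass and the energy,
$$M(u)=\int u^2\,d\bx,\qquad E(u)=\frac12\int e(u)\,d\bx,$$
are constant along smooth solutions.

Let $Q$ be the unique positive radial $H^1$ solution of $-\Delta Q+Q-Q^p=0$ (see \cite{Kw}), and let $\bi=(1,0,\dots,0)$. The solitary wave of speed $c>0$ is
$$Q_c(\bx-ct\,\bi),\qquad Q_c(\bx)=c^{1/(p-1)}Q(\sqrt c\,\bx).$$
Its orbital stability is due to de Bouard \cite{deB}. Asymptotic stability in $H^1$ is measured on regions that exclude the radiation, namely
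$$\Omega_t(\delta,\theta)=\{\,\bx:\ x>\delta t-|y|\tan\theta\,\}.$$

C\^ote, Mu\~noz, Pilod \& Simpson \cite{CMPS} proved asymptotic stability for $d=p=2$, following the method of Martel \& Merle \cite{MM}. They identified $\pi/3$ as the limiting angle, expected it to be sharp, and raised the problem of treating all powers $p$. Farah, Holmer, Roudenko \& Yang \cite{FHRY} settled the case of the 3D ZK. For data $\alpha$-close to $Q$, they obtained convergence in $L^2(\Omega_t(\delta,\theta))$ when $\delta\gtrsim\alpha$ and $\theta\le\frac\pi3-\delta$. Pilod \& Valet \cite{PV} built on both papers to prove the asymptotic stability of sums of solitary waves for $p=2$ and $d=2,3$. All of these results rest on a spectral condition that is checked numerically. The recent work of Holmer \& Roudenko \cite{HR} reduces the condition in $d=2$ to the signs of a few quantities, which are computed for $1.1\le p\le3$. To our knowledge, no proof free of numerics was available for any $d\geq2$ and any $p$.

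Concerning the Cauchy problem for the 3D ZK, Molinet \& Pilod \cite{MP} proved global well-posedness in $H^s$ for $s>1$, and Herr \& Kinoshita \cite{HK} proved local well-posedness for $s>-\frac12$. Hence each $u_0\in H^1(\R^3)$ launches a global solution $u\in C(\R;H^1)$, which is a limit of smooth solutions, locally uniformly in time. Our main result is about this solution.

\begin{theorem}[main theorem]\label{T:main}
There are $\alpha_0,\gamma,C>0$ such that the following holds. Let $0<\alpha\le\alpha_0$ and let $u$ solve the 3D ZK with $\|u_0-Q\|_{H^1}\le\alpha$. Then there are $C^1$ functions $c(t)>0$ and $\ba(t)=(a_1(t),a_\perp(t))$ for which $\eta(t)=u(t)-Q_{c(t)}(\cdot-\ba(t))$ satisfies
\begin{enumerate}
\item (orbital stability) $\|\eta(t)\|_{H^1}+|c(t)-1|\le C\alpha$ for all $t\ge0$;
\item (integrated local decay)
$$\int_0^\infty\!\!\int e^{-\gamma|x-a_1(t)|}\big(|\nabla\eta|^2+\eta^2\big)\,d\bx\,dt+\int_0^\infty\big(|c'|+|\ba'-c\,\bi|^2\big)\,dt\le C\alpha^2;$$
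\item (convergence of the parameters) $c(t)\to c_*$ and $\ba'(t)\to c_*\bi$ as $t\to+\infty$, for some $c_*>0$;
\item ($H^1$ convergence in the cone) for every $\delta\ge C\alpha^4$,
$$\|u(t)-Q_{c_*}(\cdot-\ba(t))\|_{H^1(\Omega_t(\delta,\pi/3))}\to0\quad\text{as }t\to+\infty .$$
\end{enumerate}
\end{theorem}

The region in (4) is optimal up to the value of $C$. In particular, the angle $\pi/3$ is sharp for the nonlinear flow.

\begin{theorem}[optimality]\label{T:sharp}
There is $\delta_0>0$ with the following property. Let $0<\alpha\le\alpha_0$, and suppose that either
\begin{enumerate}
\item $\frac\pi3<\theta<\frac\pi2$ and $\delta>0$, or
\item $\theta=0$ and $0<\delta\le\delta_0\alpha^4$.
\end{enumerate}
Then some solution of the 3D ZK with $\|u_0-Q\|_{H^1}\le\alpha$ has
$$\liminf_{t\to+\infty}\|\eta(t)\|_{L^2(\Omega_t(\delta,\theta))}>0.$$
\end{theorem}

The method applies to all $d\ge2$ and $1<p<1+\frac4d$. Well-posedness in $H^1$ is not known in that generality, so we use a class of weak solutions, which we construct for all $H^1$ data. The resulting statement is Theorem \ref{T:general}.

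The argument has three parts. First we show that the linearized operator has no nonzero eigenvalue on the imaginary axis. This replaces the positivity of a virial form, and it uses nothing about $Q$ except exponential decay. The Fourier transform of the potential times an eigenfunction vanishes on the real part of a cubic hypersurface in $\C^d$. We show that this vanishing spreads through a family of tubes exhausting $\C^d$, which forces superexponential decay. Irreducibility of a characteristic variety has been used in this way by H\"ormander \cite{Ho} and Kuchment \& Vainberg \cite{KV}. The link between decay rates and critical points on the variety appears in Herbst \& Skibsted \cite{HS}. The new point is that, for the right choice of tubes, none of the critical points obstructs the continuation.

Second, we deduce a resolvent bound in the exponentially weighted spaces of Pego \& Weinstein \cite{PW} and couple it to a mass monotonicity formula. This gives integrated local decay without a compactness argument. Couplings of this kind were developed for KdV-type equations by Mizumachi \& Tzvetkov \cite{MT} and Cuccagna \& Maeda \cite{CM}.

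Third, we use monotonicity with the oblique and conic weights of \cite{CMPS,FHRY}. At $\theta=\pi/3$ the dissipation degenerates in one direction. We compensate with a Gagliardo--Nirenberg inequality on hyperplanes and, for the 3D ZK, with the $L^2$ theory of \cite{HK}.

\section{Outline of the paper}\label{S:outline}

Let $\varphi(s)=(1+e^{-s})^{-1}$ and $\la y\ra_L=(L^2+|y|^2)^{1/2}$. A \emph{conic weight} is a function
$$\phi(\bx,t)=\varphi\Big(\frac{x+\kappa\la y\ra_L-r(t)}L\Big),\qquad 0\le\kappa<\sqrt3,\quad L\ge1,\quad r\in C^1 .$$
It satisfies $\phi_t=-r'\phi_x$ and $|\nabla^j\phi|\lesssim_jL^{1-j}\phi_x$ for $j\ge1$. Also $\nabla_y\phi=\phi_x\bs$, where $\bs=\kappa y/\la y\ra_L$. We set
$$q[g]=|\nabla_yg+\bs g_x|^2+(3-|\bs|^2)g_x^2,$$
so that $\phi_xq[g]=\phi_x|\nabla g|^2+2g_x\nabla\phi\cdot\nabla g$. For smooth solutions, the time derivatives of $\int\phi u^2$ and $\int\phi\,e(u)$ are
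\begin{align*}
\mathcal M_\phi(u)&=\int(\phi_t+\Delta\phi_x)u^2-\int\phi_x\big\{q[u]-2pF(u)\big\},\\
\mathcal E_\phi(u)&=\int(\phi_t+\Delta\phi_x)e(u)-\int\phi_x\Big\{\sum_{j=1}^dq[\partial_ju]+f(u)^2-f'(u)\big(|\nabla u|^2+q[u]\big)\Big\}.
\end{align*}
The next definition is modeled on the one used for the Navier--Stokes equations \cite{CKN}.

\begin{definition}[suitable solutions]\label{D:suit}
A distributional solution $u\in C([0,\infty);L^2)\cap L^\infty_{\rm loc}([0,\infty);H^1)$ of the gZK with $u(0)=u_0$ is \emph{suitable} if
\begin{enumerate}
\item $M(u(t))=M(u_0)$ and $E(u(t))\le E(u_0)$ for all $t\ge0$;
\item for each conic weight and each $T>0$, we have $\sqrt{\phi_x}\,\nabla^2u\in L^2(\R^d\times(0,T))$ and
\begin{equation}\label{E:local}
\Big[\int\phi u^2\Big]_0^T\le\int_0^T\mathcal M_\phi(u)\,dt,\qquad \Big[\int\phi\,e(u)\Big]_0^T\le\int_0^T\mathcal E_\phi(u)\,dt .
\end{equation}
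\end{enumerate}
\end{definition}

\begin{lemma}[existence]\label{L:exist}
Every $u_0\in H^1(\R^d)$ is the initial value of a suitable solution. The $H^1$ solutions of the 3D ZK are suitable.
\end{lemma}

The proof is in \S\ref{S:exist}. Define
$$\nu_n=\frac{4(p-1)}{4-n(p-1)},\qquad n=d-1,\ d .$$
The exponent $\nu_d$ has a simple meaning: a solitary wave with $L^2$ norm $\alpha$ has speed comparable to $\alpha^{\nu_d}$.

\begin{theorem}[main theorem for suitable solutions]\label{T:general}
Let $d\ge2$ and $1<p<1+\frac4d$. There are $\alpha_0,\gamma,C>0$ such that every suitable solution of the gZK with $\|u_0-Q\|_{H^1}\le\alpha\le\alpha_0$ satisfies (1)--(3) of Theorem \ref{T:main}. Moreover,
$$\|u(t)-Q_{c_*}(\cdot-\ba(t))\|_{H^1(\Omega_t(\delta,\theta))}\to0\quad\text{as }t\to+\infty$$
if $\theta=\frac\pi3$ and $\delta\ge C\alpha^{\nu_{d-1}}$, and also if $0\le\theta<\frac\pi3$ and $\delta\ge C_\theta\,\alpha^{\nu_d}$.
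\end{theorem}

We do not claim that suitable solutions are unique; the theorem applies to all of them. The exponent $\nu_d$ at the endpoint $\theta=\frac\pi3$, and the optimality of the region, are proved only for the 3D ZK.

\subsection{Outline of the linear theory}

\begin{theorem}[no embedded eigenvalues]\label{T:embedded}
Let $d\ge2$, let $\lambda\in\R\setminus\{0\}$, and suppose that $|V(\bx)|\le Ce^{-\gamma|\bx|}$ for some $\gamma>0$. If $w\in L^2(\R^d;\C)$ solves
$$\partial_x(1-\Delta-V)w=i\lambda w,$$
then $w=0$.
\end{theorem}

We prove this in \S\ref{S:embedded}. Outside that section, we use the notation
$$V_c=pQ_c^{p-1},\quad V=V_1,\quad \cL_c=c-\Delta-V_c,\quad\cL=\cL_1,\quad\Lambda Q_c=\partial_cQ_c,\quad A=\partial_x\cL .$$
We rely on the following classical facts \cite{We,Kw,CGNT}. The function $Q$ is smooth, and $|\nabla^jQ|\lesssim_jQ\lesssim e^{-|\bx|}$. Furthermore
\begin{gather}
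\ker\cL=\spn\{\partial_jQ\},\qquad\cL\Lambda Q=-Q,\qquad\la\Lambda Q,Q\ra>0,\label{E:ker}\\
\la\cL v,v\ra\gtrsim\|v\|_{H^1}^2\quad\text{if }v\perp Q,\ \nabla Q.\label{E:coer}
\end{gather}
Fix
$$\sigma=\min(1,p-1),\qquad\gamma=\sigma/16,\qquad\omega=\gamma/4 .$$
For $\frac12\le c\le2$, the functions $Q_c^\sigma$, $V_c$, $\partial_cQ_c$, $\partial_cV_c$ and their spatial derivatives are $O(e^{-8\gamma|\bx|})$. Let $\|v\|_{H^s_\omega}=\|e^{\omega x}v\|_{H^s}$ and $L^2_\omega=H^0_\omega$. Let
$$\cN=\spn\{\Lambda Q,\partial_1Q,\dots,\partial_dQ\},$$
and let $\Pi$ be the projection onto $\cN$ with kernel $\{Q,\nabla Q\}^\perp$. It is bounded on each $H^s_\omega$. By \eqref{E:ker}, $A\cN\subset\cN$ and $A^2\cN=0$.

\begin{proposition}[resolvent estimate]\label{P:res}
If $\Re\mu\ge0$, $v\in L^2_\omega$, $g\in H^{-2}_\omega$ and $(\mu-A)v-g\in\cN$, then
$$\|v\|_{L^2_\omega}\lesssim\|g\|_{H^{-2}_\omega}+\|\Pi v\|_{L^2_\omega},$$
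with a constant independent of $\mu$.
\end{proposition}

The proof is in \S\ref{S:res}, where we also deduce a linear Liouville theorem.

\subsection{Outline of the nonlinear theory}
From now on $u$ is a suitable solution with $\|u_0-Q\|_{H^1}\le\alpha\le\alpha_0$. Given $c(t)$ and $\ba(t)$, we write
\begin{gather*}
S=Q_c(\cdot-\ba),\qquad\eta=u-S,\qquad\epsilon=\eta(\cdot+\ba),\qquad\mm=\ba'-c\,\bi,\\
b(t)^2=\int e^{-2\gamma|x|}\epsilon^2,\qquad\beta(t)^2=\int e^{-\gamma|x|}\big(|\nabla\epsilon|^2+\epsilon^2\big).
\end{gather*}

\begin{lemma}[modulation]\label{L:mod}
There are $C^1$ parameters $c(t)$, $\ba(t)$ such that, for all $t\ge0$, $\epsilon\perp Q_c,\nabla Q_c$ and
\begin{equation}\label{E:mod}
\|\epsilon\|_{H^1}+|c-1|\lesssim\alpha,\qquad|c'|\lesssim b^2+b^{p-1}\beta^2,\qquad|\mm|\lesssim b+b^{p-1}\beta^2 .
\end{equation}
\end{lemma}

\begin{proposition}[local decay]\label{P:decay}
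We have $\int_0^\infty\beta^2\,dt\lesssim\alpha^2$, and $b(t)\to0$ as $t\to+\infty$.
\end{proposition}

These are proved in \S\ref{S:mod} and \S\ref{S:decay}. Together they give items (1)--(3) of Theorems \ref{T:main} and \ref{T:general}. Since $Q_{c(t)}\to Q_{c_*}$ in $H^1$, it then remains to estimate $\eta$ on $\Omega_t(\delta,\theta)$.

\begin{proposition}[convergence in a cone]\label{P:cone}
There is $C_0=C_0(d,p)$ with the following property. Let $0<\delta\le\frac12$ and $0\le\theta\le\frac\pi3$. Suppose that there are a constant $C_1$ and a continuous function $K:[0,\infty)\to[0,\frac14]$ such that
$$\limsup_{T\to\infty}\frac1T\int_0^TK\,dt\le\frac\delta2$$
and
\begin{equation}\label{E:absorb}
C_0\int\phi_x|\eta(t)|^{p-1}g^2\le\int\phi_xq[g]+\big(K(t)+C_1L^{-2}\big)\int\phi_xg^2
\end{equation}
for all $t\ge0$, all conic weights with $\kappa\le\tan\theta$, and all $g$ with $\sqrt{\phi_x}\,g\in H^1$. Then $\|\eta(t)\|_{H^1(\Omega_t(\delta,\theta))}\to0$ as $t\to+\infty$.
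\end{proposition}

This is proved in \S\ref{S:cone}, where a constant $K$ gives Theorem \ref{T:general}. A time-dependent $K$ gives Theorem \ref{T:main} in \S\ref{S:3D}. Theorem \ref{T:sharp} is proved in \S\ref{S:sharp}.

\subsection{Notational conventions}
We write $\|\cdot\|_r$ for the $L^r(\R^d)$ norm and $\la\cdot,\cdot\ra$ for the $L^2$ pairing. Integrals with no variable indicated are over $\R^d$. The norm of $L^m_yL^\infty_x$ is $\|\sup_x|\cdot|\|_{L^m_y}$. We use $\hat g(\bxi)=\int e^{-i\bxi\cdot\bx}g$ and $U(t)=e^{-t\partial_x\Delta}$. Unless we say otherwise, implicit constants depend only on $d$ and $p$.

\section{Weighted inequalities and existence of suitable solutions}\label{S:exist}

In this section we record the inequalities that control the nonlinear terms, and then prove Lemma \ref{L:exist}.

\begin{lemma}[weighted Gagliardo--Nirenberg]\label{L:GN}
Let $L\ge1$, and let $\psi>0$ satisfy $|\nabla\psi|\lesssim L^{-1}\psi$. For $0<s\le p-1$,
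\begin{align}
\int\psi|v|^sg^2&\lesssim\|v\|_2^s\int\psi\big(|\nabla g|^2+g^2\big),\label{E:GN1}\\
\int\psi|v|^{p-1}g^2&\le\int\psi|\nabla g|^2+C\big(\|v\|_2^{\nu_d}+L^{-2}\big)\int\psi g^2.\label{E:GN2}
\end{align}
If $\phi$ is a conic weight, $W\ge0$ and $m>\max(1,\frac{d-1}2)$, then
\begin{equation}\label{E:GN3}
\int\phi_xWg^2\le\int\phi_xq[g]+C\Big(\|W\|_{L^m_yL^\infty_x}^{2m/(2m-d+1)}+L^{-2}\Big)\int\phi_xg^2,
\end{equation}
where $C$ does not depend on $\kappa$ or $L$.
\end{lemma}

\begin{proof}
On $\R^n$, for $m>\max(1,\frac n2)$, the H\"older and Gagliardo--Nirenberg inequalities give
\begin{equation}\label{E:GN0}
\int_{\R^n}Wh^2\lesssim\|W\|_{L^m}\|h\|_{L^2}^{2-n/m}\|\nabla h\|_{L^2}^{n/m}.
\end{equation}
Take $n=d$, $W=|v|^s$, $m=2/s$ and $h=\sqrt\psi\,g$. Young's inequality then gives \eqref{E:GN1} and \eqref{E:GN2}.

For \eqref{E:GN3}, choose a partition $\sum_j\chi_j(y)^2=1$ with bounded overlap, such that $|\nabla\chi_j|\lesssim L^{-1}$ and $\chi_j$ is supported in $|y-y_j|\lesssim L$. Let $\bs_j=\bs(y_j)$ and $X_j=\nabla_y+\bs_j\partial_x$. On the support of $\chi_j$,
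$$|\bs-\bs_j|^2\lesssim L^2\la y\ra_L^{-2}\le3-|\bs|^2,\qquad\text{and hence}\qquad|X_jg|^2\lesssim q[g].$$
On each hyperplane $x-\bs_j\cdot y=\text{const}$, parametrized by $y$, the gradient is $X_j$. Apply \eqref{E:GN0} there with $n=d-1$ and $h=\chi_j\sqrt{\phi_x}\,g$, bounding $W$ by $\sup_xW$. Now use Young's inequality with a small constant, integrate over the hyperplanes, and sum over $j$. Derivatives falling on $\chi_j\sqrt{\phi_x}$ produce the term $L^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:exist}]
Let $f_n\in C^1$ equal $f$ on $[-n,n]$ and be affine on the two remaining half-lines. Then $|f_n'(v)|\le p|v|^{p-1}$. Define $F_n$ and $e_n$ from $f_n$, and solve
$$\partial_tu_n+\partial_x(\Delta u_n+f_n(u_n))=\tfrac1n\Delta u_n,\qquad u_n(0)=u_0 .$$
The map $v\mapsto\partial_xf_n(v)$ is globally Lipschitz from $L^2$ to $H^{-1}$ and sends $H^1$ to $L^2$. Hence there is a global solution in $C_tH^1\cap L^2_{t,\rm loc}H^2$.

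For a weight $\phi$ that is bounded together with its derivatives, integration by parts gives
\begin{equation}\label{E:kato}
-2\int\phi\,g\,\partial_x\Delta g=\int\Delta\phi_x\,g^2-\int\big(\phi_x|\nabla g|^2+2g_x\nabla\phi\cdot\nabla g\big).
\end{equation}
We apply this to mollifications of $u_n$ and $\partial_ju_n$, and use the chain rule for $\int\phi F_n(u_n)$. With the index $n$ dropped, the nonlinear terms in the energy balance are
\begin{multline*}
-2\la\nabla\partial_xf(u),\phi\nabla u\ra+2\la\partial_x(\Delta u+f(u)),\phi f(u)\ra\\
=\int\big\{2f'(u)(\phi_x|\nabla u|^2+u_x\nabla\phi\cdot\nabla u)-2F(u)\Delta\phi_x-\phi_xf(u)^2\big\}.
\end{multline*}
Thus $u_n$ satisfies \eqref{E:local} with equality, after replacing $f$ by $f_n$ and $2pF$ by $2(uf_n-F_n)$, and adding to the two integrands the terms
$$\frac1n\int\big(\Delta\phi\,u_n^2-2\phi|\nabla u_n|^2\big),\qquad\frac1n\int\big(\Delta\phi\,e_n(u_n)-2\phi|\nabla^2u_n|^2+2\phi f_n'(u_n)|\nabla u_n|^2\big).$$

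First take $\phi=1$. The mass does not increase. By \eqref{E:GN2}, $\frac d{dt}\int e_n\le\frac Cn\|\nabla u_n\|_2^2$ and $\|\nabla u_n\|_2^2\le2\int e_n+C$. So $u_n$ is bounded in $L^\infty([0,T];H^1)$, with constants depending on $u_0$ and $T$. By \eqref{E:GN2}, the added terms are then at most $C/n$, both for $\phi=1$ and for conic weights.

Next take $\phi=\chi(\bx/\rho)$, with $\chi=0$ near the origin and $\chi=1$ near infinity. The mass identity gives $\int\phi u_n^2\le\int\phi u_0^2+C/\rho$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];L^2\cap L^{p+1})$ for every $T$. The limit $u$ is a solution and satisfies Definition \ref{D:suit}(1).

Finally let $\phi$ be a conic weight. Since $\kappa<\sqrt3$, we have $q[g]\gtrsim_\kappa|\nabla g|^2$. The energy identity and \eqref{E:GN2} therefore bound $\sqrt{\phi_x}\,u_n$ in $L^2_tH^2$. By interpolation and Sobolev embedding, $\sqrt{\phi_x}\,\nabla u_n$ converges strongly in $L^2_t(L^2\cap L^{4/(3-p)})$. Also $f_n'(u_n)\to f'(u)$ in $L^{2/(p-1)}$, boundedly in $t$. So all terms in the identities converge, except for $\int\phi|\nabla u_n(T)|^2$, $\iint\phi_xq[\partial_ju_n]$ and $\iint\phi_xf_n(u_n)^2$. These three are lower semicontinuous and have the right sign, and \eqref{E:local} follows.

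For the 3D ZK, the same passage to the limit applies to smooth approximations of $u$.
\end{proof}

\section{Absence of embedded eigenvalues}\label{S:embedded}

In this section we prove Theorem \ref{T:embedded}. After complex conjugation we may assume $\lambda>0$. We write points of $\C\times\C^{d-1}$ as
$$\bxi=(\xi,\zeta),\qquad\xi=\tau+is,\qquad\zeta=k+i\ell,$$
and put $\zeta^2=\sum_j\zeta_j^2$. Define
$$P(\bxi)=\xi(1+\xi^2+\zeta^2)-\lambda,\qquad\Sigma=\{P=0\},\qquad H(\bxi)=3s^2+|\ell|^2 .$$
On $\Sigma$ we have $\xi\ne0$. The gradient $\nabla P=(1+3\xi^2+\zeta^2,\,2\xi\zeta)$ could vanish there only if $\zeta=0$ and $\xi^2=-\frac13$, and such a point is not on $\Sigma$. So $\Sigma$ is a complex manifold. At its real points, $\xi>0$ and $\partial_\xi P>0$.

The coefficient $3$ in $H$ is chosen for the sake of the next lemma.

\begin{lemma}[no nonreal local minima]\label{L:min}
Every local minimum point of $H|_\Sigma$ is real.
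\end{lemma}

\begin{proof}
Consider a critical point of $H|_\Sigma$ with $H>0$. Then $\Im((3s,\ell)\cdot\bv)=0$ for all tangent vectors $\bv$. The tangent space is complex, so $(3s,\ell)\cdot\bv=0$ on it. Hence $\nabla P$ is a complex multiple of $(3s,\ell)$. In each of two cases we find a curve in $\Sigma$ along which $H$ decreases. Below, $\mathbf e$ is a unit vector in $\R^{d-1}$.

\emph{Case 1: $\ell=0$.} Then $\zeta=0$ and $s\ne0$. The equation $\Im P=0$ gives $s^2=1+3\tau^2$, so that $1+3\xi^2=-2s(s-3i\tau)$. Follow the curve in $\Sigma$ given by
$$\zeta(t)=it\,\mathbf e,\qquad\xi(t)=\xi+\frac{\xi}{1+3\xi^2}\,t^2+O(t^4).$$
Since $\Im\frac\xi{1+3\xi^2}=-\frac{s^2+3\tau^2}{2s(s^2+9\tau^2)}$, along this curve
$$H=3s^2-\frac{2s^2}{s^2+9\tau^2}\,t^2+O(t^4).$$

\emph{Case 2: $\ell\ne0$.} Then $\zeta$ is a complex multiple of $\ell$. So $\zeta=(k+i\ell)\mathbf e$, where now $k$ and $\ell>0$ are scalars. The critical point equation reads
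$$\ell\,(1+3\xi^2+\zeta^2)=6s\,\xi\,(k+i\ell).$$
Its imaginary and real parts are
$$k(\ell^2-3s^2)=0,\qquad\ell\,(1+3\tau^2+k^2+3s^2-\ell^2)=6s\tau k .$$
If $\ell^2=3s^2$, the second equation gives $1+3\tau^2+k^2=\pm2\sqrt3\,\tau k$, which is impossible. Thus $k=0$ and $\ell^2=1+3\tau^2+3s^2$. It follows that $\Im P=-4s^3$, so $s=0$. Then $P=-2\tau^3-\lambda$, and therefore
$$\xi=-m,\qquad\zeta^2=-1-3m^2,\qquad H=1+3m^2,\qquad\text{where }2m^3=\lambda .$$
Follow the curve $\xi(t)=-m/(1+it)$, with $\zeta(t)=(k(t)+i\ell(t))\mathbf e$ determined by $P=0$:
$$\zeta(t)^2=\frac\lambda{\xi(t)}-1-\xi(t)^2=-1-3m^2+3m^2t^2-4im^2t^3-5m^2t^4+O(t^5).$$
The imaginary part shows that $k(t)=O(t^3)$. Consequently
$$\ell(t)^2=k(t)^2-\Re\zeta(t)^2=1+3m^2-3m^2t^2+5m^2t^4+O(t^5).$$
Also $s(t)=mt/(1+t^2)$, so $3s(t)^2=3m^2t^2-6m^2t^4+O(t^6)$. Adding,
$$H=1+3m^2-m^2t^4+O(t^5).\qedhere$$
\end{proof}

\begin{lemma}[connectedness]\label{L:conn}
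For each $R>0$, every connected component of $\Sigma_R=\Sigma\cap\{H<R^2\}$ contains a real point.
\end{lemma}

\begin{proof}
A component is open and closed in $\Sigma_R$. If it is bounded, then $H$ attains a minimum on it, and Lemma \ref{L:min} applies.

Suppose that it is unbounded. Since $\Im\bxi$ is bounded, the component contains points where $|1+\xi^2+\zeta^2|$ is arbitrarily large. At such points $|\xi|<1$ and $|k|$ is large. For large $|\mu|$, the equation $\xi^3+\mu\xi=\lambda$ has exactly one root $\Xi(\mu)$ in the unit disc. This root is holomorphic in $\mu$ and real for real $\mu$, and $\Xi'(\mu)=O(|\mu|^{-2})$. The path
$$\zeta_t=k+it\ell,\qquad\xi_t=\Xi(1+\zeta_t^2),\qquad0\le t\le1,$$
joins a real point of $\Sigma$ to the given point. We have $|\partial_t\xi_t|\lesssim|\ell||k|^{-3}$, and so $|\Im\xi_t|\lesssim t|\ell||k|^{-3}$. Therefore
$$\partial_tH\ge t|\ell|^2(2-C|k|^{-6})\ge0,$$
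and the path stays in $\Sigma_R$.
\end{proof}

Let $D_R=\{\bv\in\R^d:3v_1^2+v_2^2+\dots+v_d^2<R^2\}$. Let $\mathcal X_R$ be the space of functions $G$ with $e^{\bv\cdot\bx}G\in L^2$ for all $\bv\in D_R$. By the Paley--Wiener theorem \cite[Ch.~III]{SW}, their Fourier transforms are exactly the holomorphic functions on the tube $\{H<R^2\}$ whose $L^2$ norms on $\R^d+i\bv$ are locally bounded in $\bv$.

\begin{lemma}[division]\label{L:div}
Let $G\in\mathcal X_R$, and suppose that $\hat G=0$ on $\Sigma\cap\R^d$. Then $\xi\hat G/P=\hat w$ for some $w\in\mathcal X_R$. If $r>0$ and $\bv\pm r\mathbf e_2\in D_R$, where $\mathbf e_2$ is the unit vector in the direction $y_1$, then
\begin{equation}\label{E:div}
\|e^{\bv\cdot\bx}w\|_2\le\frac1{r\max(r,|v_2|)}\,\sup_{|t|\le r}\|e^{\bv\cdot\bx+ty_1}G\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Near a real point, $\Sigma$ is the graph of a holomorphic function of $\zeta$ that is real for real $\zeta$. So $\hat G$ vanishes on $\Sigma$ near each real point. By Lemma \ref{L:conn} and the identity theorem, it vanishes on all of $\Sigma_R$. Since $\nabla P\ne0$ on $\Sigma$, the function $W=\xi\hat G/P$ is holomorphic on the tube.

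We now use a form of the Ehrenpreis--Malgrange inequality. Let $\Im\bxi=\bv$ and $\xi\ne0$. For $|z|\le r$,
$$\hat G(\bxi+z\mathbf e_2)=(z-z_1)(z-z_2)\,W(\bxi+z\mathbf e_2),\qquad z_1+z_2=-2\zeta_1 .$$
In particular $\max_j|z_j|\ge|v_2|$. The mean of $\log|z-z_j|$ over $|z|=r$ is $\log\max(r,|z_j|)$. The subharmonicity of $\log|W|$ and Jensen's inequality therefore give
$$|W(\bxi)|^2\le\frac1{r^2\max(r,|v_2|)^2}\cdot\frac1{2\pi}\int_0^{2\pi}|\hat G(\bxi+re^{i\vartheta}\mathbf e_2)|^2\,d\vartheta .$$
Integrate in $\Re\bxi$ and apply Plancherel's theorem. This gives the locally uniform $L^2$ bounds, and also \eqref{E:div}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:embedded}]
Let $G=Vw$. Then $G\in\mathcal X_\gamma$, and $P\hat w=\xi\hat G$ on $\R^d$. The function $1/P$ is not square integrable near any real zero of $P$, so $\hat G=0$ on $\Sigma\cap\R^d$.

If $G\in\mathcal X_R$, then $w\in\mathcal X_R$ by Lemma \ref{L:div}. Since $D_{R+\gamma}=D_R+D_\gamma$ and $|\bv|<\gamma$ on $D_\gamma$, this implies $G\in\mathcal X_{R+\gamma}$. Hence $w\in\mathcal X_R$ for every $R$. Now \eqref{E:div}, with $r=\gamma$ and $\bv=t\mathbf e_2$, gives
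$$\|e^{ty_1}w\|_2\le\frac C{\gamma t}\,\|e^{ty_1}w\|_2<\infty\qquad\text{for all }t>0.$$
Taking $t$ large, we conclude that $w=0$.
\end{proof}

\section{Proof of the resolvent estimate}\label{S:res}

In this section we prove Proposition \ref{P:res}. Let $A_0=\partial_x(1-\Delta)$. For $0\le s\le\omega$, the symbol $p_s(\tau,k)$ of $e^{sx}A_0e^{-sx}$ satisfies
$$\Re p_s=-s(1-s^2+3\tau^2+|k|^2),\qquad\Im p_s=\tau(1-3s^2+\tau^2+|k|^2).$$
For $\Re\mu\ge0$, the resolvent $R_0(\mu)=(\mu-A_0)^{-1}$ therefore has the following properties.
\begin{itemize}
\item It maps $H^j_\omega$ to $H^{j+2}_\omega$, with norm bounded uniformly in $\mu$, and it is norm continuous in $\mu$.
\item Its norm from $H^{-1}_\omega$ to $L^2_\omega$ tends to $0$ as $|\mu|\to\infty$.
\item If $\Re\mu>0$ and $G\in L^2\cap L^2_\omega$, then $R_0(\mu)\partial_xG$ belongs to $H^2$, and its Fourier transform is
\begin{equation}\label{E:mult}
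\frac{i\xi\,\hat G}{\mu-i\xi(1+|\bxi|^2)},\qquad\bxi\in\R^d.
\end{equation}
Indeed, this multiplier extends to a bounded holomorphic function of $\xi$ on $0\le\Im\xi\le\omega$, and on $\R^d$ it is $O(\la\bxi\ra^{-2})$.
\end{itemize}

\begin{lemma}[no nonzero eigenvalues]\label{L:eig}
If $w\in L^2_\omega$, $Aw=\mu w$, $\Re\mu\ge0$ and $\mu\ne0$, then $w=0$.
\end{lemma}

\begin{proof}
Put $G=Vw$. Then $e^{\gamma|\bx|}G\in L^2$ and $w=-R_0(\mu)\partial_xG$.

Suppose $\Re\mu>0$. Then $w\in H^2$, and so $\cL w$ and $\partial_x\cL w$ lie in $L^2$. Pairing the equation with $\cL w$ and taking real parts gives $\la\cL w,w\ra=0$. Pairing it with $Q$ gives $\la w,Q\ra=0$. By \eqref{E:coer}, $w\in\spn\{\partial_jQ\}$. Hence $\mu w=0$.

Suppose $\mu=i\lambda$. We may assume $\lambda>0$. For $t>0$ let $w_t=-R_0(\mu+t)\partial_xG$. Then $w_t\to w$ in $L^2_\omega$ as $t\to0$, and $\hat w_t=\xi\hat G/(P+it)$ by \eqref{E:mult}. Since $\int w_t\bar G\to\int V|w|^2$, which is real,
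$$\int\frac{t\,\xi\,|\hat G|^2}{P^2+t^2}\,d\bxi\to0\qquad\text{as }t\to0.$$
On $\{\xi\le0\}$ we have $|P|\ge\lambda+|\xi|$, so this region contributes $O(t)$. On $\{\xi>0\}$ the integrand is nonnegative. A real zero of $P$ at which $\hat G\ne0$ would contribute a positive amount in the limit. So $\hat G=0$ on $\Sigma\cap\R^d$, and Lemma \ref{L:div} gives $\xi\hat G/P\in L^2$. By dominated convergence, $w_t$ converges in $L^2$. Thus $w\in L^2$, and Theorem \ref{T:embedded} applies.
\end{proof}

\begin{lemma}[generalized kernel]\label{L:gker}
If $v\in L^2_\omega$ and $Av\in\cN$, then $v\in\cN$.
\end{lemma}

\begin{proof}
Write $Av=n_0\Lambda Q+\sum_jn_j\partial_jQ$. Pairing with $Q$ gives $n_0=0$.

For $j\ge2$, let $\Psi_j=\int_{-\infty}^x\partial_jQ\,dx'$. The function $e^{-\omega x}\Psi_j$ lies in every Sobolev space, and $\la Av,\Psi_j\ra=-\la v,\cL\partial_jQ\ra=0$. By parity in $y$,
$$0=n_j\la\partial_jQ,\Psi_j\ra=\frac{n_j}2\int_{\R^{d-1}}\Big(\partial_j\int_\R Q\,dx\Big)^2dy .$$
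So $n_j=0$ for $j\ge2$.

Thus $w=v+n_1\Lambda Q$ solves $\partial_x\cL w=0$. Since $\partial_x$ is injective on $H^{-2}_\omega$, we get $\cL w=0$. The operator $1-\Delta$ is inverted by the same convolution on $L^2_\omega$ and on $L^2$. Hence $w=(1-\Delta)^{-1}(Vw)\in H^2$, and $w\in\cN$ by \eqref{E:ker}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:res}]
Replacing $v$ by $v-\Pi v$, we may assume $\Pi v=0$. Then $n=(\mu-A)v-g$ equals $-\Pi Av-\Pi g$, so it is bounded by $\|v\|_{L^2_\omega}+\|g\|_{H^{-2}_\omega}$.

If the estimate fails, there are sequences with $\|v_j\|_{L^2_\omega}=1$, $\Pi v_j=0$, $g_j\to0$ in $H^{-2}_\omega$, $n_j\to n$ in $\cN$, and
$$v_j=R_0(\mu_j)\big(g_j+n_j-\partial_x(Vv_j)\big).$$
If $|\mu_j|\to\infty$, the right side tends to $0$, which is absurd. So we may assume $\mu_j\to\mu$. The map $v\mapsto\partial_x(Vv)$ is compact from $L^2_\omega$ to $H^{-2}_\omega$. Hence a subsequence of $v_j$ converges to some $v\ne0$ with $\Pi v=0$ and $(\mu-A)v=n$.

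If $\mu=0$, then $v\in\cN$ by Lemma \ref{L:gker}. If $\mu\ne0$, then $n=(\mu-A)n'$ for some $n'\in\cN$, and $v=n'$ by Lemma \ref{L:eig}. In both cases $v=\Pi v=0$, a contradiction.
\end{proof}

We will use the proposition in a time-dependent form. For $\mu_0>0$, put
$$[h]^2=\int_0^\infty e^{-2\mu_0t}h(t)^2\,dt .$$

\begin{lemma}[smoothing estimate]\label{L:smooth}
Suppose that $\partial_tz=Az+g+n$ for $t>0$, where $z$, $g$, $n$ are bounded functions of $t$ with values in $L^2_\omega$, $H^{-2}_\omega$, $\cN$, respectively. Then, uniformly in $\mu_0$,
$$\big[\|z\|_{L^2_\omega}\big]\lesssim\|z\|_{L^2((0,1);L^2_\omega)}+\big[\|g\|_{H^{-2}_\omega}+\|\Pi z\|_{L^2_\omega}\big].$$
\end{lemma}

\begin{proof}
Let $\vartheta(t)$ be smooth, with $\vartheta(0)=0$ and $\vartheta=1$ for $t\ge1$. Then $\vartheta z$ solves the same equation with sources $\vartheta g+\vartheta'z$ and $\vartheta n$, and with zero initial value. Take the Laplace transform on the line $\Re\mu=\mu_0$, apply Proposition \ref{P:res}, and use Plancherel's theorem.
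\end{proof}

\begin{remark}[linear Liouville property]
Let $z\in L^\infty(\R;L^2_\omega)$ solve $\partial_tz=Az+n$ with $n\in L^\infty(\R;\cN)$ and $\Pi z=0$. Letting $\mu_0\to0$ in the lemma gives $\int_{t_0}^\infty\|z\|_{L^2_\omega}^2\lesssim\int_{t_0}^{t_0+1}\|z\|_{L^2_\omega}^2$ for all $t_0$. Hence $z\in L^2(\R;L^2_\omega)$, and sending $t_0\to-\infty$ shows that $z=0$.
\end{remark}

\section{Decomposition of solutions near a solitary wave}\label{S:mod}

In this section we prove Lemma \ref{L:mod}. The argument is the classical one \cite{We,deB}, arranged so that it needs continuity in $L^2$ only.

Let $N=f(Q_c+\epsilon)-f(Q_c)-V_c\epsilon$. Treating $|\epsilon|\le\frac12Q_c$ and $|\epsilon|>\frac12Q_c$ separately, we find
\begin{equation}\label{E:N}
|N|\lesssim\big(|\epsilon|^\sigma+|\epsilon|^{p-1}\big)|\epsilon|,\qquad Q_c|N|\lesssim Q_c^\sigma\big(\epsilon^2+|\epsilon|^{p+1}\big).
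\end{equation}
By \eqref{E:GN1} with $\psi=e^{-\gamma|x|}$, $v=e^{-\gamma|x|}\epsilon$ and $g=\epsilon$,
\begin{equation}\label{E:Nloc}
\int e^{-7\gamma|\bx|}|\epsilon|^{p+1}\lesssim b^{p-1}\beta^2,\qquad\int e^{\gamma|\bx|}Q_c|N|\lesssim b^2+b^{p-1}\beta^2 .
\end{equation}

Fix a small $L^2$ neighborhood of the set of translates of $Q$. As long as $u(t)$ stays in it, the implicit function theorem and \eqref{E:ker} provide $c$ and $\ba$ with $\epsilon\perp Q_c,\nabla Q_c$ and $\|\epsilon\|_2+|c-1|$ small. These parameters are $C^1$ in time, because $u\in C^1_tH^{-3}$ and the orthogonality conditions involve Schwartz functions.

Mass conservation reads $M(u_0)=M(Q_c)+\|\epsilon\|_2^2$, and so $|c-1|\lesssim\alpha+\|\epsilon\|_2^2$. The function $Q_c$ is a critical point of $J_c=E+\frac c2M$, and $J_c(u(t))\le J_c(u_0)$. Expanding both sides about $Q_c$ and using \eqref{E:GN1}, we get
$$\tfrac12\la\cL_c\epsilon,\epsilon\ra-C\|\epsilon\|_2^\sigma\|\epsilon\|_{H^1}^2\le J_c(u_0)-J_c(Q_c)\lesssim\alpha^2+|c-1|^2 .$$
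With \eqref{E:coer}, this gives $\|\epsilon\|_{H^1}+|c-1|\lesssim\alpha$. By continuity, $u(t)$ never leaves the neighborhood.

The remainder solves
\begin{equation}\label{E:eps}
\partial_t\epsilon=\partial_x(\cL_c\epsilon-N)+\mm\cdot\nabla(Q_c+\epsilon)-c'\Lambda Q_c .
\end{equation}
Differentiating $\la\epsilon,Q_c\ra=0$ gives
$$c'\la\Lambda Q_c,Q_c-\epsilon\ra=\la N,\partial_xQ_c\ra .$$
Differentiating $\la\epsilon,\nabla Q_c\ra=0$ gives $|\mm|\lesssim b+\int Q_c|N|+|c'|$. Now \eqref{E:mod} follows from \eqref{E:Nloc}.

\section{Integrated local decay}\label{S:decay}

In this section we prove Proposition \ref{P:decay}. We begin by showing that little radiation reaches the soliton from the right.

\begin{lemma}[monotonicity for $\epsilon$]\label{L:mono}
Let $L\in\{1/\gamma,2/\gamma\}$, $\rho\ge0$ and $\phi=\varphi((x-\rho)/L)$. Put $D(t)^2=\int\phi_x(|\nabla\epsilon|^2+\epsilon^2)$. Then, uniformly in $\rho$ and $\mu_0$,
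\begin{equation}\label{E:mono}
[D]\lesssim\alpha+e^{-\rho/(2L)}[b].
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta^2=u^2-2Su+S^2$, and use the conic weight with $\kappa=0$ and $r=a_1+\rho$. We treat $u^2$ by \eqref{E:local}, $Su$ by the weak form of the equation, and $S^2$ by direct differentiation. In the frame of the soliton, the result is
\begin{equation}\label{E:epsmono}
\begin{aligned}
\Big[\int\phi\epsilon^2\Big]_0^T\le\int_0^T\!\!\int\Big\{&(\phi_{xxx}-a_1'\phi_x)\epsilon^2-\phi_x\big(3\epsilon_x^2+|\nabla_y\epsilon|^2\big)+2\phi_x\Gamma\\
&-2\phi N\partial_xQ_c+2\phi\,\epsilon\,(\mm\cdot\nabla Q_c-c'\Lambda Q_c)\Big\}\,d\bx\,dt,
\end{aligned}
\end{equation}
where $\Gamma=\epsilon f(Q_c+\epsilon)-F(Q_c+\epsilon)+F(Q_c)$. To identify the integrand, note that at a fixed time both expressions for it are continuous functionals of $u(t)\in H^1$. For $u(t)\in C_c^\infty$ they agree, by \eqref{E:eps}, \eqref{E:kato} and the identity
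$$\epsilon_x\big(f(Q_c+\epsilon)-f(Q_c)\big)=\partial_x\big(F(Q_c+\epsilon)-F(Q_c)-f(Q_c)\epsilon\big)-N\partial_xQ_c .$$

We have $a_1'\ge\frac34$ and $|\phi_{xxx}|\le\frac14\phi_x$. So the first two terms in \eqref{E:epsmono} contribute at most $-\frac12D^2$. Next, $|\Gamma|\lesssim Q_c^{p-1}\epsilon^2+|\epsilon|^{p+1}$ and $\phi+\phi_x\lesssim e^{-\rho/L}e^{\gamma|x|}$. By \eqref{E:GN1}, \eqref{E:Nloc} and \eqref{E:mod}, the remaining terms are
$$O\big(\alpha^\sigma D^2+e^{-\rho/L}(b^2+\alpha^\sigma\beta^2)\big).$$
Since $\phi_x\gtrsim e^{-\rho/L}e^{-\gamma|x|}$, we have $e^{-\rho/L}\beta^2\lesssim D^2$. For small $\alpha_0$ we obtain
$$\int_0^TD^2\,dt\lesssim\alpha^2+e^{-\rho/L}\int_0^Tb^2\,dt .$$
Integrating against $2\mu_0e^{-2\mu_0T}dT$ gives \eqref{E:mono}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:decay}]
Let $\rho>0$ be a large constant, and set
$$Y^2=\int_{x<\rho+2}e^{2\omega x}\big(|\nabla\epsilon|^2+\epsilon^2\big),\qquad Z^2=\int_{\rho<x<\rho+1}e^{2\omega x}\big(|\nabla\epsilon|^2+\epsilon^2\big).$$
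We apply Lemma \ref{L:mono} three times: with shift $0$, with shift $\rho$ and $L^{-1}=2\omega$, and with shift $\rho$ and $L^{-1}=4\omega$. This gives, in turn,
\begin{equation}\label{E:YZ}
[\beta]\lesssim\alpha+[b],\qquad[Y]\lesssim e^{\omega\rho}\alpha+[b],\qquad[Z]\lesssim e^{\omega\rho}\alpha+e^{-\omega\rho}[b].
\end{equation}

Let $\chi$ be a smooth function of $x-\rho$, equal to $1$ for $x\le\rho$ and to $0$ for $x\ge\rho+1$. Put $z=\chi\epsilon$, so that $\|z\|_{L^2_\omega}\lesssim e^{\omega\rho}\alpha$. By \eqref{E:eps}, $\partial_tz=Az+g+n$, where $n=\mm\cdot\nabla Q-c'\Lambda Q\in\cN$ and
\begin{align*}
g={}&(\chi A-A\chi)\epsilon+\chi\big\{(c-1)\epsilon_x+\mm\cdot\nabla\epsilon-\partial_x((V_c-V)\epsilon)\big\}-\chi\partial_xN\\
&+\mm\cdot(\chi\nabla Q_c-\nabla Q)-c'(\chi\Lambda Q_c-\Lambda Q).
\end{align*}
We estimate these terms in $H^{-2}_\omega$.
\begin{itemize}
\item The commutator has order two, with coefficients supported in $\rho\le x\le\rho+1$. It is $O(Z)$.
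\item The term in braces is $O(\alpha Y)$.
\item The term $\chi\partial_xN$ is $O(\alpha^\sigma Y)$. This follows by duality from \eqref{E:N} and the bound $\int|\epsilon|^s|h_1h_2|\lesssim\alpha^s\|h_1\|_{H^1}\|h_2\|_{H^1}$ for $0<s\le p-1$, which is a consequence of \eqref{E:GN1}.
\item The second line is $O((\alpha+e^{-\gamma\rho})\beta)$, by \eqref{E:mod}.
\end{itemize}
The orthogonality conditions give $\la z,Q\ra=\la\epsilon,\chi Q-Q_c\ra$, and likewise for $\nabla Q$. So $\Pi z$ is also $O((\alpha+e^{-\gamma\rho})\beta)$. Finally, $b\le\|z\|_{L^2_\omega}+e^{-\gamma\rho/2}\beta$. Lemma \ref{L:smooth} and \eqref{E:YZ} now yield
$$[b]\le Ce^{\omega\rho}\alpha+C\big(e^{-\omega\rho}+\alpha^\sigma\big)[b],$$
with $C$ independent of $\rho$ and $\mu_0$.

The quantity $[b]$ is finite. Fix $\rho$ large and then $\alpha_0$ small, to get $[b]\lesssim\alpha$ and hence $[\beta]\lesssim\alpha$. Letting $\mu_0\to0$ proves the first claim.

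By \eqref{E:eps}, $\partial_t\epsilon$ is bounded in $H^{-3}$. Since $\epsilon$ is bounded in $H^1$, it is uniformly continuous in $L^2$. So $b$ is uniformly continuous and square integrable, and $b(t)\to0$.
\end{proof}

\section{Local decay implies convergence in the cone}\label{S:cone}

In this section we prove Proposition \ref{P:cone} and complete the proof of Theorem \ref{T:general}.

\begin{proof}[Proof of Proposition \ref{P:cone}]
Let $T$ be large and let $L\ge2/\gamma$ be fixed below. Take the conic weight with $\kappa\le\tan\theta$, $\kappa<\sqrt3$ and
$$r(t)=\delta T-\int_t^T\big(K+\tfrac\delta4\big)\,dt' .$$
Then $0<r'\le\frac38$, $r(T)=\delta T$, and $r(0)\ge\frac14\delta T-o(T)$. All estimates below are uniform in $\kappa$ and $T$.

The position of the soliton relative to the front is
$$h(t)=L^{-1}\big(a_1(t)+\kappa\la a_\perp(t)\ra_L-r(t)\big).$$
By \eqref{E:mod}, $h'\ge1/(2L)$, and so $\int_0^T\varphi'(h)\,dt\le2L$. Moreover
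\begin{equation}\label{E:phih}
\phi(\bx+\ba,t)\le\varphi(h)e^{\gamma|\bx|},\qquad\phi_x(\bx+\ba,t)\le\varphi'(h)e^{\gamma|\bx|}.
\end{equation}
For fixed $t$, we have $h(t)\to-\infty$ as $T\to\infty$. By Proposition \ref{P:decay} and dominated convergence,
$$\Theta(T):=\int_0^T\varphi(h)\beta^2\,dt\to0 .$$

Let $\mathcal F=\mathcal M_\phi+\mathcal E_\phi$ and
$$I(t)=\int\phi\,\big(e(u)+u^2-e(S)-S^2\big).$$
We have $\partial_tS=-cS_x-\mm\cdot\nabla S+c'\partial_cS$, and the first term is the time derivative of an exact solitary wave. Therefore
$$\frac d{dt}\int\phi\,(e(S)+S^2)=\mathcal F(S)+O\big(\varphi'(h)|\mm|+\varphi(h)|c'|\big).$$
By \eqref{E:local} and \eqref{E:mod},
\begin{equation}\label{E:I}
I(T)\le I(0)+\int_0^T\big\{\mathcal F(u)-\mathcal F(S)+C\varphi'(h)\beta+C\varphi(h)\beta^2\big\}\,dt .
\end{equation}

Insert $u=S+\eta$ in $\mathcal F(u)$. Each quadratic term splits into its value at $S$, its value at $\eta$, and a bilinear part. After one integration by parts where $\nabla^2\eta$ occurs, the bilinear parts are $O(\int\phi_xS(|\eta|+|\nabla\eta|))$. For the other terms we use the following pointwise bounds, in which $B[u]=|\nabla u|^2+q[u]$:
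\begin{gather*}
|F(u)-F(S)-F(\eta)|\lesssim S\big(|\eta|+|\eta|^p\big),\\
f(S)^2-f(u)^2\le2f(S)\,|f(u)-f(S)|\lesssim S\big(|\eta|+|\eta|^p\big),\\
|f'(u)B[u]-f'(S)B[S]|\lesssim\big(|\eta|^\sigma+|\eta|^{p-1}\big)S^2+\big(S^{p-1}+|\eta|^{p-1}\big)\big(S|\nabla\eta|+|\nabla\eta|^2\big).
\end{gather*}
Also $|\eta|^{p-1}S|\nabla\eta|\le|\eta|^{p-1}(S^2+|\nabla\eta|^2)$. Apart from multiples of $\int\phi_x|\eta|^{p-1}(\eta^2+|\nabla\eta|^2)$, all of these errors are bounded by a constant times
$$\int\phi_xS^\sigma\big(|\eta|^\sigma+|\eta|^{p+1}+|\nabla\eta|+|\nabla\eta|^2\big)\lesssim\varphi'(h)\beta^\sigma,$$
where we used \eqref{E:phih}, \eqref{E:Nloc} and H\"older's inequality. So there is $C_0=C_0(d,p)$ such that
$$\mathcal F(u)-\mathcal F(S)\le\sum_g\int\phi_x\big\{(CL^{-2}-r')g^2-q[g]+C_0|\eta|^{p-1}g^2\big\}+C\varphi'(h)\beta^\sigma,$$
where $g$ runs over $\eta,\partial_1\eta,\dots,\partial_d\eta$.

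Fix $L$ with $(C+C_1)L^{-2}\le\delta/4$. Since $r'=K+\delta/4$, hypothesis \eqref{E:absorb} shows that the sum is nonpositive. Then \eqref{E:I} and H\"older's inequality give
$$I(T)\le I(0)+C_L\big(\Theta(T)^{\sigma/2}+\Theta(T)\big).$$
As $T\to\infty$ we have $r(0)\to\infty$, and so $I(0)\to0$ by dominated convergence. Hence $\limsup I(T)\le0$.

For a lower bound, expand $I(T)$ in the same way and integrate $\phi\nabla S\cdot\nabla\eta$ by parts. By \eqref{E:GN1} with $\psi=\phi$ and by \eqref{E:Nloc},
$$I(T)\ge\frac12\int\phi\,\big(|\nabla\eta|^2+\eta^2\big)(T)-C\,b(T)^\sigma .$$
We know that $b(T)\to0$, and $\phi(\cdot,T)\ge\frac12$ on $\{x+\kappa|y|>\delta T\}$. So the $H^1$ norm of $\eta(T)$ on this set tends to $0$, uniformly in $\kappa$. To finish, take $\kappa=\tan\theta$ if $\theta<\frac\pi3$, and let $\kappa\nearrow\sqrt3$ at fixed $T$ if $\theta=\frac\pi3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
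Items (1)--(3) follow from Lemma \ref{L:mod} and Proposition \ref{P:decay}.

For $\theta=\frac\pi3$, apply \eqref{E:GN3} with $W=C_0|\eta|^{p-1}$ and $m=2/(p-1)$. Since $\|\eta\|_{L^2_yL^\infty_x}\lesssim\|\eta\|_{H^1}\lesssim\alpha$, we obtain \eqref{E:absorb} with the constant $K=C\alpha^{\nu_{d-1}}$.

For $\theta<\frac\pi3$, we have $q[g]\gtrsim_\theta|\nabla g|^2$ whenever $\kappa\le\tan\theta$. So \eqref{E:GN2}, applied to a multiple of $\eta$, gives \eqref{E:absorb} with $K=C_\theta\,\alpha^{\nu_d}$.

In both cases Proposition \ref{P:cone} applies for $2K\le\delta\le\frac12$. For $\delta>\frac12$, use the inclusion $\Omega_t(\delta,\theta)\subset\Omega_t(\frac12,\frac\pi3)$.
\end{proof}

\section{The optimal speed for the 3D ZK}\label{S:3D}

In this section we prove Theorem \ref{T:main}(4), so $d=3$ and $f(u)=u^2$. At $\theta=\frac\pi3$, Theorem \ref{T:general} requires $\delta\gtrsim\alpha^2$. We gain the remaining factor $\alpha^2$ by averaging in time.

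Let $X^{0,j}$ be the Bourgain space with norm $\|U(-t)v(t)\|_{H^j_tL^2_\bx}$. Herr \& Kinoshita \cite[Theorem 3.1]{HK} proved that there are $j\in(\frac12,1)$ and $j'\in(j-1,0)$ with
\begin{equation}\label{E:HK}
\|\partial_x(vw)\|_{X^{0,j'}}\lesssim\|v\|_{X^{0,j}}\|w\|_{X^{0,j}} .
\end{equation}
Their solution $u$ lies in $X^{0,j}$ locally in time. So does $S$, which is $C^1$ in time with values in $H^3$, and hence so does $\eta$. We also need a consequence of the Strichartz estimates of Linares \& Saut \cite{LS}, whose short proof we recall.

\begin{lemma}[Strichartz estimate]\label{L:Str}
We have $\|v\|_{L^{6/5}_t([0,1];L^6_yL^\infty_x)}\lesssim\|v\|_{X^{0,j}}$.
\end{lemma}

\begin{proof}
Since $j>\frac12$, it suffices to treat $v=U(t)\psi$ with $\|\psi\|_2=1$. For $M\in2^{\mathbb Z}$, let $P_M$ be the Littlewood--Paley projection to $|\xi|\sim M$ in the $x$ variable. After the Gaussian integration in the transverse frequencies, the kernel of $P_M^2U(t)$ becomes
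$$\frac Ct\int_\R\chi(\xi/M)\,\xi^{-1}\exp i\Big(t\xi^3+x\xi-\frac{|y|^2}{4t\xi}\Big)\,d\xi,\qquad\chi\in C_c^\infty(\R\setminus\{0\}).$$
The third derivative of the phase has modulus at least $6|t|$. By van der Corput's lemma, the kernel is $O(\min(|t|^{-1},M^{-1}|t|^{-4/3}))$. Interpolation and the $TT^*$ argument give
$$\|P_Mv\|_{L^3_tL^6_\bx}\lesssim1,\qquad\|P_Mv\|_{L^{9/4}_tL^6_\bx}\lesssim M^{-1/3}.$$
By Bernstein's inequality in $x$, the required norm of $P_Mv$ is $O(\min(M^{1/6},M^{-1/6}))$. Now sum over $M$.
\end{proof}

\begin{lemma}[time average]\label{L:avg}
We have
$$\limsup_{T\to\infty}\frac1T\int_0^T\|\eta\|_{L^6_yL^\infty_x}^{6/5}\,dt\lesssim\alpha^4 .$$
\end{lemma}

\begin{proof}
The remainder solves
$$\partial_t\eta+\partial_x(\Delta\eta+\eta^2)=G,\qquad G=-2\partial_x(S\eta)+\mm\cdot\nabla S-c'\partial_cS .$$
Here $\|G\|_2\lesssim\beta$, so $G\in L^2(\R^3\times(0,\infty))$ by Proposition \ref{P:decay}.

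Let $\ell=\delta_1\alpha^{-2}$, where $\delta_1$ is a small absolute constant, and put
$$v(\bx,t)=\ell^2\eta(\ell\bx,t_0+\ell^3t).$$
This function solves the same equation with a rescaled source $\tilde G$. We have
$$\|v(0)\|_2\lesssim\ell^{1/2}\alpha=\delta_1^{1/2},\qquad\|\tilde G\|_{L^2(\R^3\times(0,1))}=\ell^2\|G\|_{L^2(\R^3\times(t_0,t_0+\ell^3))},$$
and the last quantity tends to $0$ as $t_0\to\infty$.

Since $L^2\subset X^{0,j'}$, the contraction argument based on \eqref{E:HK} applies on $[0,1]$ for large $t_0$. It produces a solution of norm at most $1$ in $X^{0,j}([0,1])$. Solutions in this space are unique, again by \eqref{E:HK}, so this solution is $v$. By Lemma \ref{L:Str} and scaling, for all large $t_0$,
$$\frac1{\ell^3}\int_{t_0}^{t_0+\ell^3}\|\eta\|_{L^6_yL^\infty_x}^{6/5}\,dt=\ell^{-2}\int_0^1\|v\|_{L^6_yL^\infty_x}^{6/5}\,dt\lesssim\alpha^4 .$$
The norm of $\eta$ is also integrable on bounded time intervals, by Lemma \ref{L:Str}. The claim follows.
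\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:exist} and Theorem \ref{T:general}, only (4) remains. Split $\eta=\eta_{\rm lo}+\eta_{\rm hi}$ with a smooth cutoff at $|\xi|\sim\alpha^{-2}$. The low-frequency projection is a convolution in $x$, so it is bounded on $L^6_yL^\infty_x$ uniformly in $\alpha$. Bernstein's inequality and $\|\eta\|_{H^1}\lesssim\alpha$ give
$$\|\eta_{\rm lo}\|_{L^6_yL^\infty_x}\lesssim\alpha^{-1/3}\|\eta\|_6\lesssim\alpha^{2/3},\qquad\|\eta_{\rm hi}\|_{L^2_yL^\infty_x}^2\lesssim\alpha^2\|\eta_x\|_2^2\lesssim\alpha^4 .$$
Apply \eqref{E:GN3} to $W=2C_0|\eta_{\rm lo}|$ with $m=6$, and to $W=2C_0|\eta_{\rm hi}|$ with $m=2$. Averaging the two inequalities gives \eqref{E:absorb} with $\theta=\frac\pi3$ and
$$K(t)=C\big(\|\eta_{\rm lo}(t)\|_{L^6_yL^\infty_x}^{6/5}+\alpha^4\big).$$
This function is continuous, since $\eta\in C_tH^1$, and $K\lesssim\alpha^{4/5}$. By Lemma \ref{L:avg}, its upper time average is $O(\alpha^4)$. So Proposition \ref{P:cone} applies with $\delta=C\alpha^4$, and larger values of $\delta$ give smaller regions.
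\end{proof}

\section{Optimality of the region}\label{S:sharp}

In this section we prove Theorem \ref{T:sharp}. The angle is limited by linear waves, and the speed by small solitary waves.

\begin{proof}[Proof in case (1)]
The phase of $U(t)$ is $\xi(\xi^2+|k|^2)$. Its group velocity and its Hessian determinant are
$$\bv(\xi,k)=-(3\xi^2+|k|^2,\ 2\xi k)\qquad\text{and}\qquad8\xi(3\xi^2-|k|^2).$$
The condition $\bv\in\Omega_1(\delta,\theta)$ reads
$$2\tan\theta\,|\xi||k|-3\xi^2-|k|^2>\delta .$$
Since $\tan\theta>\sqrt3$, it holds on a nonempty open set. Choose a point $\bxi_0$ in this set at which the Hessian is nondegenerate. Let $\psi$ be real, with $\|\psi\|_{H^1}=1$ and with $\hat\psi\in C_c^\infty$ supported close to $\pm\bxi_0$.

For $t_0\ge1$, put $w(t)=U(t+t_0)\psi$. Stationary and nonstationary phase give
$$\|w(t)\|_{W^{1,\infty}}\lesssim_\psi(t+t_0)^{-3/2},\qquad\lim_{t\to\infty}\|w(t)\|_{L^2(\R^3\setminus\Omega_t(\delta,\theta))}=0 .$$
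Take $u_0=Q+\alpha w(0)$. Then $\frac d{dt}\la u,w\ra=\la u^2,w_x\ra$. By mass conservation,
$$\la u(t),w(t)\ra\ge\alpha\|\psi\|_2^2-C_\psi t_0^{-1/2}\ge\tfrac12\alpha\|\psi\|_2^2\qquad\text{for all }t\ge0,$$
provided that $t_0$ is large. Since $\la S(t),w(t)\ra\to0$, we conclude that
$$\liminf_{t\to\infty}\|\eta(t)\|_{L^2(\Omega_t(\delta,\theta))}\ge\tfrac12\alpha\|\psi\|_2 .\qedhere$$
\end{proof}

\begin{proof}[Proof in case (2)]
For $c\le1$ we have $\|Q_c\|_{H^1}\le c^{1/4}\|Q\|_{H^1}$. Put $c_1=(\alpha/(2\|Q\|_{H^1}))^4$. Valet \cite{Va} proved that for any finite family of solitary waves with distinct speeds, the 3D ZK has a smooth solution that converges to their sum in $H^1$ as $t\to+\infty$. So there is a solution $u^*$ with
$$\|u^*(t)-Q(\cdot-t\bi)-Q_{c_1}(\cdot-c_1t\bi)\|_{H^1}\to0 .$$
For large $T$, the solution $u(\bx,t)=u^*(\bx+T\bi,t+T)$ satisfies $\|u_0-Q\|_{H^1}\le\alpha$.

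Let $\delta\le c_1/2$. For large $t$, the unit ball centered at $(c_1(t+T)-T)\bi$ lies in $\Omega_t(\delta,0)$. Both $Q(\cdot-t\bi)$ and $S(t)$ tend to $0$ on this ball, because $a_1'\ge\frac34$ and $c_1$ is small. So the $L^2$ norm of $\eta(t)$ on the ball tends to $\|Q_{c_1}\|_{L^2(|\bx|<1)}>0$.
\end{proof}

\end{document}
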